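\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{The final state of settling solids\\ in a 3D Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

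\begin{abstract}
We study $N$ heavy convex solids that sink in a viscous incompressible fluid, for arbitrary data of finite energy. With no-slip conditions and generic solids, every weak solution settles on a frictionless static packing, and each gap closes at an exponential rate proportional to the force it carries in this packing. The positions relax much more slowly, with an exponent that does not depend on the viscosity: a ball of radius $a$ in a spherical container of radius $R$ approaches the bottom like $t^{-2a/R}$. With a small slip length $\beta$, the first collision occurs after a time of order $|\ln\beta|$, and we compute the constant inside a potential well.
\end{abstract}

\section{Introduction}

Heavy solids dropped in a liquid end up in a heap at the bottom of the container. It is not obvious that the Navier--Stokes equations predict this. With no-slip conditions, a ball that falls towards a wall never reaches it \cite{Hi07,HT09}. G\'erard-Varet, Hillairet and Wang \cite{GHW} proved that this paradox disappears when the fluid slips on both surfaces, for a ball moving along a symmetry axis above a flat wall. Such results decide whether contact takes place. They do not say where the solids go, how fast they get there, or how long one must wait for slip to act. {\em We answer these questions for any number of convex solids, without symmetry and without smallness of the data.}

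\medskip
The solids $S_1(t),\dots,S_N(t)$ move in a bounded domain $\Omega\subset\R^3$. The rest $F(t)$ of $\Omega$ is filled with a fluid of density $\rho_F>0$ and viscosity $\mu>0$:
\begin{equation}\label{NS}
\rho_F(\pa_tu+u\cdot\nabla u)-\mu\Delta u+\nabla p=-\rho_Fge_3,\qquad \dv u=0\qquad\text{in }F(t).
\end{equation}
Each solid has a bounded positive density $\rho_i$, possibly non-uniform, and obeys Newton's laws under gravity and the fluid stress. We extend $u$ by the rigid velocities and set $S_0=\R^3\setminus\Omega$. The symbol $[u]$ stands for the fluid velocity minus the velocity of the adjacent solid or wall. With $n$ the outer normal to $F(t)$, the boundary conditions are
\begin{equation}\label{BC}
[u]\cdot n=0,\qquad [u]\times n=-2\beta\,(D(u)n)\times n\qquad\text{on }\pa F(t).
\end{equation}
Here $\beta\ge0$ is the slip length, and $\beta=0$ is the no-slip case.

A configuration is a point $q=(X_i,O_i)_{i\le N}$ of $(\R^3\times SO(3))^N$ for which the solids do not overlap and stay in $\overline\Omega$. Configurations form a compact set. The total energy is $E=E_c+\Phi$, where $E_c$ is the kinetic energy of the fluid and the solids, and
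\begin{equation}\label{Phi}
\Phi(q)=g\sum_{i=1}^N\int_{S_i}(\rho_i-\rho_F)\,x_3\,dx=\sum_{i=1}^N(w_iX_i+O_ib_i)\cdot e_3 .
\end{equation}
The number $w_i$ is the apparent weight of $S_i$, and $b_i\in\R^3$ is its moment.

\medskip
Weak solutions are constructed in \cite{DE,Fe} for $\beta=0$, and in \cite{GH14} for one solid with slip. The contact problem has been studied for rough bodies \cite{GH10,GH12}, in a degenerate geometry \cite{HT10}, and for several spheres in $\R^3$ \cite{HS}. Much less is known about large times. Feireisl and Ne\v casov\'a \cite{FN} show that a single heavy body approaches the bottom of the container. Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} prove the return to equilibrium of a spring-mounted ellipse that stays away from the walls. For one sphere falling straight on a plane, the quasi-steady Stokes model predicts an exponential decay of the gap \cite{Br}, and a contact time logarithmic in the slip length \cite{Ho}. We know of no proof of these two laws for \eqref{NS}--\eqref{BC}, and of no description of the final state of several solids.

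\medskip
We make two standing assumptions.
\begin{enumerate}
\item[A1.] The solids are smooth and convex, with positive principal curvatures, and $w_i>0$.
\item[A2.] $\Omega$ is smooth and convex. Its principal curvatures are smaller than all those of the solids.
\end{enumerate}
For a pair $\al=\{i,j\}$ with $0\le i<j\le N$, let $h_\al(q)$ be the distance between $S_i$ and $S_j$. The contact $\al$ is {\em closed} if $h_\al=0$. Near such a configuration $h_\al$ is smooth, and it is attained at a single pair of points $y_\al=(y_\al^i,y_\al^j)$. We regard them as material points of $\pa S_i$ and $\pa S_j$. Take coordinates $(x,z)\in\R^2\times\R$ centered at $y_\al^i$, with $e_z$ along the common normal and pointing to $S_j$. The two surfaces are then graphs $z=z_-(x)$ and $z=z_+(x)$, and the matrix $A_\al=\nabla^2(z_+-z_-)(0)$ is positive definite. We set
\[
c_\al=\frac6{\tr A_\al},\qquad \cD_\al=\frac{12\pi\mu}{\tr A_\al\sqrt{\det A_\al}},
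\]
and extend them to positive smooth functions of $q$. The classical lubrication force is $-\cD_\al h_\al'/h_\al$ \cite{Cox}. For a ball of radius $a$ above a plane, $\cD_\al=6\pi\mu a^2$.
\begin{enumerate}
\item[A3.] In each configuration, the differentials $dh_\al$ of the closed contacts are linearly independent.
\end{enumerate}
We call a configuration {\em critical} if
\[
d\Phi=\sum_{\al\text{ closed}}\lambda_\al\,dh_\al .
\]
The numbers $\lambda_\al$ are the {\em contact forces}, and we put $\lambda_\al=0$ for open contacts. A contact is {\em loaded} if $\lambda_\al\ne0$. An {\em equilibrium} is a critical configuration with all $\lambda_\al\ge0$, that is, a static packing without friction or adhesion. The {\em load} of $S_j$ is the measure $L_j=\sum_{\al\ni j}\lambda_\al\delta_{y_\al^j}$.
\begin{enumerate}
\item[A4.] Two critical configurations with the same value of $\Phi$ have the same loads $L_0,\dots,L_N$ and the same vectors $O_i^Te_3$.
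\end{enumerate}
Assumption A3 always holds for one solid. {\em Both A3 and A4 hold for generic shapes and moments}: this is Proposition \ref{generic}. We cannot assume that equilibria are isolated. A solid resting on one point can turn about the vertical, whatever its shape.

\medskip
Our main result describes the final state. Weak solutions are defined in Section \ref{sec2}.

\begin{theorem}[No-slip case]\label{thm1}
Let $\beta=0$ and assume A1--A3. Every weak solution is global and its kinetic energy tends to $0$. There are $c,C>0$ such that, for large $t$,
\begin{equation}\label{exp}
e^{-Ct}\le\min_\al h_\al(t)\le e^{-ct}.
\end{equation}
If A4 also holds, there is an equilibrium $q_\infty$ with the following properties.
\begin{enumerate}
\item[(i)] For every pair $\al$,
\[
\lim_{t\to\infty}\frac{\cD_\al(q(t))\,|\ln h_\al(t)|}{t}=\lambda_\al(q_\infty).
\]
\item[(ii)] For every loaded contact of $q_\infty$, $y_\al(q(t))\to y_\al(q_\infty)$.
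\item[(iii)] If no loaded contact of $q_\infty$ has a vertical normal, then $q(t)\to q_\infty$ outside a set of times of density zero. Otherwise the same holds up to rotations about these vertical normals.
\item[(iv)] If $q_\infty$ is a strict local minimizer of $\Phi$, then $q(t)\to q_\infty$ with no exceptional set.
\end{enumerate}
\end{theorem}

So the contact network is formed in infinite time, and the static forces can be read off the gaps. A time-averaged form of (i) holds without A4; see \eqref{avg}.

\medskip
The positions converge much more slowly than the gaps. To state the rate, let $\xi$ be a rigid velocity of the solids. Let $\tau_\al(\xi)$ be the tangential velocity of $S_j$ relative to $S_i$ at $y_\al^j$, and let $\varpi$ be their relative angular velocity. Define
\begin{gather*}
\sigma_\al(\xi)=e_z\times\varpi-\tfrac12\nabla^2(z_++z_-)(0)\,\tau_\al(\xi),\\
K_\al(\xi,\xi')=\tau_\al(\xi)\cdot\tau_\al(\xi')+6\,\sigma_\al(\xi)\cdot A_\al^{-1}\big(\tr A_\al+\tfrac12A_\al\big)^{-1}\sigma_\al(\xi').
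\end{gather*}
Let $q_\infty$ be an equilibrium whose closed contacts are all loaded. Suppose that the manifold on which they stay closed has positive dimension. Its tangent space at $q_\infty$ carries two quadratic forms: the Hessian $\mathcal H$ of $\Phi$ and the friction form $\cK=\sum_\al\lambda_\al c_\al^{-1}K_\al$. If both are positive definite, we call $q_\infty$ {\em nondegenerate} and set
\[
\kappa=\min_{\xi\ne0}\ \mathcal H(\xi,\xi)/\cK(\xi,\xi).
\]
This number depends neither on $\mu$ nor on $g$.

\begin{theorem}[Rate of relaxation]\label{thm2}
Let $\beta=0$ and assume A1--A3.
\begin{enumerate}
\item[(a)] If a weak solution converges to a nondegenerate equilibrium $q_\infty$, then $t^\kappa(q(t)-q_\infty)$ has a limit, in any chart.
\item[(b)] Consider one homogeneous ball of radius $a$. Suppose that $\pa\Omega$ has principal curvatures $k_1,k_2>0$ at its lowest point, and let $X_\infty$ be the lowest position of the center. For every weak solution, $t^\kappa(X(t)-X_\infty)$ has a limit, where
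\[
\kappa=\min_{j=1,2}\ ak_j\Big(1+\frac{2(1-ak_j)}{2-ak_1-ak_2}\Big).
\]
\end{enumerate}
In both cases there is a nonempty open set of initial data for which all weak solutions converge to this equilibrium and the limit is not zero.
\end{theorem}

In a spherical container of radius $R$ one finds $\kappa=2a/R$, whatever the fluid and the weight of the ball. We have not seen this power law stated before, even at a formal level.

\begin{theorem}[Slip case]\label{thm3}
Assume A1--A3 and fix the initial data. There are $c,C>0$ such that, for all small $\beta>0$, the first collision time $T_\beta$ of any weak solution satisfies
\[
c|\ln\beta|\le T_\beta\le C|\ln\beta|.
\]
Let $\mathcal W$ be the connected component of $\{\Phi\le E(0)\}$ that contains $q(0)$. Suppose that all critical configurations in $\mathcal W$ minimize $\Phi$ on $\mathcal W$. Suppose also that they have the same forces $\lambda_\al$, and the same $\cD_\al$ at loaded contacts. Then
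\[
\lim_{\beta\to0}\frac{T_\beta}{|\ln\beta|}=\min_{\lambda_\al>0}\frac{\cD_\al}{\lambda_\al}.
\]
\end{theorem}

For a ball of density $\rho_S$ above a flat floor, with too little energy to reach the top of the container, this gives
\[
T_\beta\sim\frac{9\mu}{2(\rho_S-\rho_F)ga}\,|\ln\beta| .
\]
It is the logarithmic law of \cite{Ho}, for the nonlinear system and without symmetry.

\medskip
We now explain the proofs. As in \cite{Hi07,HT09,GH10,GHW}, we test the momentum equation with an approximate Stokes flow. In the toy model $h''+\cD h'/h=-w$, one integration gives $\cD|\ln h|=wt+O(1)$, so the logarithm of the gap records the impulse transmitted by the contact. This observation is the basis of the adhesion potential of Maury \cite{Ma} and Lefebvre \cite{Le}. A related potential of contact is used in \cite{BHPS}. We show that a corrected quantity $\Gamma_\al$, equal to $\cD_\al|\ln(h_\al+\beta)|$ up to a bounded term, plays this role for the full system.

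Sliding and rolling meet a resistance proportional to $\Gamma_\al$ (see \cite{GCB} for a sphere), so friction grows like $t$. Velocities are then of order $1/t$, which explains the power law. They are not integrable, and the tangential forces are as large as gravity. Moreover, spinning about a contact normal meets no singular resistance, so that a cluster may move fast although its gaps are exponentially small. {\em The main point is to choose test functions for which $\Gamma_\al$ only multiplies the relative sliding and rolling at the same contact.} The dissipation controls exactly these products. The outcome is an identity between measures on the surfaces of the solids, \eqref{meas}, which forces the loads to converge. To use it we need the drag for all rigid motions and all convex gaps, with a remainder that is bounded uniformly in $h$ and $\beta$.

\medskip
Section \ref{sec2} defines weak solutions and fixes the geometry. Sections \ref{sec3}, \ref{sec4} and \ref{sec5} prove the three theorems. The estimates on the test function are in Appendix \ref{appA}, and genericity is proved in Appendix \ref{appB}.

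\section{Weak solutions and geometry of the gaps}\label{sec2}

Throughout, $0\le\beta\le\frac12$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for a two-sided bound. Constants never depend on $\beta$ or on the size of the gaps, unless this is stated.

\subsection{Definition of weak solutions}

Let $q$ have no closed contact. We denote by $\cV(q)$ the space of fields $v\in L^2_\sigma(\Omega)$ that are $H^1$ in $F$ and rigid in each solid. If $\beta=0$ we also require $[v]=0$. The {\em rigid part} of $v$ is a tangent vector to the configuration space. We set
\[
\cE(v,v')=2\int_FD(v):D(v')+\frac1\beta\int_{\pa F}[v]\cdot[v'],\qquad \|v\|^2=\cE(v,v).
\]
The boundary term is absent if $\beta=0$. Let $\rho$ be the density of the fluid and the solids.

\begin{definition}\label{def}
A weak solution on $[0,T)$, with data $(q_0,u_0)$ of finite energy and no closed contact, is a pair $(q,u)$ with the following properties.
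\begin{enumerate}
\item[1)] The curve $q$ is locally Lipschitz, has no closed contact, and $q(0)=q_0$. Either $T=\infty$, or $\min_\al h_\al\to0$ as $t\to T$.
\item[2)] $u\in L^\infty(0,T;L^2(\Omega))$. For a.e.\ $t$, $u(t)$ belongs to $\cV(q(t))$ and has rigid part $V=q'$.
\item[3)] Let $\varphi_q\in\cV(q)$ be smooth in $(q,x)$ up to the boundary, on the fluid and on the solids separately. Put $\varphi(t)=\varphi_{q(t)}$. Then $\int_\Omega\rho u\cdot\varphi$ is absolutely continuous, takes the initial value given by the data, and
\begin{equation}\label{weak}
\frac d{dt}\int_\Omega\rho u\cdot\varphi=\int_\Omega\rho u\cdot(\pa_t\varphi+u\cdot\nabla\varphi)-g\int_\Omega\rho\,\varphi\cdot e_3-\mu\,\cE(u,\varphi),
\end{equation}
the derivatives of $\varphi$ being taken piecewise.
\item[4)] For $s=0$ and for a.e.\ $s$, and then for a.e.\ $t>s$,
\begin{equation}\label{energy}
E(t)+\mu\int_s^t\|u\|^2\le E(s).
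\end{equation}
\end{enumerate}
\end{definition}

Item 3) is the usual weak formulation, restricted to test functions that follow the solids, as in \cite{HT09,GHW}. Item 4) is the strong form of the energy inequality. The constructions of \cite{DE,Fe,GH14} yield it in the usual way, because the approximate solutions converge strongly in $L^2$. For $\beta>0$, \cite{GH14} deals with one solid. We make no existence claim for several solids with slip, and Theorem \ref{thm3} applies to any solution in the sense above.

\begin{lemma}\label{poinc}
If $v\in\cV(q)$ has rigid part $V$, then $|V|+\|v\|_{L^2(\Omega)}\lesssim\|v\|$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. By convexity, almost every line parallel to $e$ meets $\pa F$ at most $2N+2$ times. Along such a line, $v\cdot e$ has derivative $e\cdot D(v)e$ in the fluid. It is constant in the solids, vanishes outside $\Omega$, and jumps by $\pm[v]\cdot e$. Hence $\sup|v\cdot e|^2\lesssim\int|D(v)|^2+\sum|[v]|^2$ on the line. Integrate over the lines.
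\end{proof}

In particular $E_c\lesssim\|u\|^2$. By \eqref{energy}, $E_c$ and $\int_0^T\|u\|^2$ are bounded in terms of $E(0)$.

\subsection{The gaps}

By A2 and Blaschke's rolling theorem, a solid touches the wall in at most one point. No third solid passes through a contact point. By compactness, we can therefore fix small $r_0$ and $\delta_0$ such that the following holds whenever $h_\al\le2\delta_0$.

The points $y_\al$ are unique and smooth in $q$. The set $\{|x|\le2r_0,\ z_-<z<z_+\}$ lies in the fluid, and these sets are disjoint for distinct pairs. On it, the slopes $\nabla z_\pm$ are small, and the width $H=z_+-z_-$ satisfies
\[
H\asymp h_\al+|x|^2,\qquad |\nabla H|\asymp|x|,\qquad H\le r_0 .
\]
By A3, we may also assume that the $dh_\al$ with $h_\al\le2\delta_0$ are linearly independent.

For a rigid velocity $\xi$ we put
\[
|\xi|_\al=|dh_\al[\xi]|+|\tau_\al(\xi)|+|\sigma_\al(\xi)|.
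\]
This vanishes exactly when $S_j$ spins about the $z$-axis relative to $S_i$. Such a spin does not move $y_\al$. As $(dh_\al,\tau_\al,\sigma_\al)$ has constant rank, we get
\begin{equation}\label{dy}
|dy_\al[\xi]|\lesssim|\xi|_\al .
\end{equation}
Finally, $\tr A_\al$ is a sum of curvatures at the two points $y_\al$. {\em So $c_\al$ is a function of $y_\al$ alone} when $h_\al\le2\delta_0$.

\section{Proof of settling with no-slip conditions}\label{sec3}

The first two subsections hold for every $\beta\in[0,\frac12]$.

\subsection{The test functions}

\begin{lemma}\label{drag}
There are fields $\varphi_q[\xi]\in\cV(q)$, linear in $\xi$, with rigid part $\xi$ and smooth as in Definition \ref{def}, and functions $G_\al(q)\ge0$ supported in $\{h_\al\le\delta_0\}$, with the following properties.
\begin{enumerate}
\item[(a)] On $\{h_\al\le\delta_0\}$,
\[
G_\al=\frac{2\pi}{\sqrt{\det A_\al}}\,|\ln(h_\al+\beta)|+O(1).
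\]
For each $d>0$, $G_\al$ and $dG_\al$ are bounded on $\{h_\al\ge d\}$.
\item[(b)] If $v\in\cV(q)$ has rigid part $V$, then $G_\al|dh_\al[V]|+G_\al^{1/2}|V|_\al\lesssim\|v\|$.
\item[(c)] For such $v$ and for $|\xi|\le1$,
\[
-\cE(\varphi_q[\xi],v)=\sum_\al\Big\{dh_\al[\xi]\,\big(c_\al\,dG_\al[V]+O(G_\al|V|_\al)\big)-G_\al K_\al(\xi,V)\Big\}+O(\|v\|).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{inertia}
Let $\xi(q)$ be a smooth vector field, let $(q,u)$ be a weak solution, and put $\varphi(t)=\varphi_{q(t)}[\xi(q(t))]$. For a.e.\ $t$,
\[
\|\varphi\|_{L^2(\Omega)}\lesssim1,\qquad\int_\Omega\big(|u||\pa_t\varphi|+|u|^2|\nabla\varphi|\big)\lesssim\|u\|^2 .
\]
\end{lemma}

Both lemmas are proved in Appendix \ref{appA}.

\subsection{Consequences of the weak formulation}

Set
\begin{equation}\label{Gamma}
\Gamma_\al=\mu c_\al G_\al=\cD_\al|\ln(h_\al+\beta)|+O(1),\qquad\Gamma=1+\sum_\al\Gamma_\al .
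\end{equation}
For a smooth vector field $\xi$, let $M_\xi(t)=\int_\Omega\rho u\cdot\varphi$ with $\varphi$ as in Lemma \ref{inertia}. Then $|M_\xi|\lesssim E_c^{1/2}$. Since $\int_\Omega\varphi=0$, the gravity term in \eqref{weak} equals $-d\Phi[\xi]$. The two lemmas give
\begin{equation}\label{star}
M_\xi'=-d\Phi[\xi]+\mu\sum_\al\Big\{dh_\al[\xi]\big(c_\al G_\al'+O(G_\al|V|_\al)\big)-G_\al K_\al(\xi,V)\Big\}+O(\|u\|+\|u\|^2).
\end{equation}
Note that $|K_\al(\xi,V)|\lesssim|V|_\al$. By Lemma \ref{drag}(b), $G_\al|V|_\al\lesssim\Gamma^{1/2}\|u\|$. All our error terms will thus be bounded by
\[
r(t_0,t)=1+\int_{t_0}^t\Gamma^{1/2}\|u\|\,ds,\qquad r(t)=r(0,t).
\]

By A3 and a partition of unity, there are smooth fields $\xi^\al$, supported in $\{h_\al<2\delta_0\}$, such that
\[
dh_{\al'}[\xi^\al]=\delta_{\al\al'}\qquad\text{wherever }h_{\al'}\le\delta_0 .
\]
The smooth function $d\Phi[\xi^\al]$ equals $\lambda_\al$ at each critical configuration. We denote it by $\lambda_\al(q)$ everywhere. Let $\cC$ be the set of critical configurations. It is compact.

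\begin{proposition}\label{key}
Every weak solution has the following properties, for $0\le t_0\le t<T$.
\begin{enumerate}
\item[(i)] For each smooth function $\chi$ of the contact points,
\begin{equation}\label{impulse}
\Big[\chi(y_\al)\,\Gamma_\al\Big]_{t_0}^t=\int_{t_0}^t\chi(y_\al)\,\lambda_\al(q)\,ds+O\big(r(t_0,t)\big).
\end{equation}
\item[(ii)] $\Gamma(t)\lesssim\Gamma(t_0)+t-t_0$.
\item[(iii)] If $\mathcal X$ is compact and disjoint from $\cC$, then $|\{s\le t:\ q(s)\in\mathcal X\}|\le C_{\mathcal X}\,r(t)$.
\item[(iv)] $t\lesssim\Gamma(t)+\Gamma(0)+r(t)$.
\end{enumerate}
The constants depend on the solution only through a bound on $E(0)$.
\end{proposition}

\begin{proof}
(i) Take $\xi=\chi(y_\al)\xi^\al$ in \eqref{star}. The only derivative $G'_{\al'}$ that remains is $G_\al'$, and
\[
\mu\chi c_\al G_\al'=(\chi\Gamma_\al)'-\mu G_\al(\chi c_\al)'.
\]
The product $\chi c_\al$ depends only on $y_\al$. By \eqref{dy}, the last term is $O(G_\al|V|_\al)$. Integrate in time, using the bounds on $M_\xi$ and $\int\|u\|^2$.

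(ii) Take $\chi=1$ and let $\bar\Gamma=\sup_{[t_0,t]}\Gamma$. Then
\[
\bar\Gamma\lesssim\Gamma(t_0)+(t-t_0)+\bar\Gamma^{1/2}(t-t_0)^{1/2},
\]
and the last term can be absorbed.

(iii) Let $q_*\notin\cC$. Near $q_*$ there is a smooth field $\xi$ with $d\Phi[\xi]\ge1$ and with $dh_\al[\xi]=0$ for all contacts closed at $q_*$. The other gaps are bounded below there. Adding finitely many such fields with nonnegative cut-offs, we obtain $\xi$ and $d>0$ such that
\[
d\Phi[\xi]\ge\mathbf 1_{\mathcal X},\qquad dh_\al[\xi]=0\ \text{ on }\{h_\al<d\}\text{ for every }\al .
\]
By Lemma \ref{drag}(a), $dh_\al[\xi]\,G_\al'=O(|V|)$. So \eqref{star} gives $\int_0^td\Phi[\xi]\lesssim r(t)$.

(iv) Let $\xi$ be the vertical translation of all the solids, so that $d\Phi[\xi]=\sum_i w_i>0$. For a pair of solids, $dh_\al[\xi]=0$. For a wall contact, $dh_\al[\xi]$ is the vertical component of the wall normal, which is a function of $y_\al$. We integrate by parts as in (i).
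\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm1}}

Let $\beta=0$. By (ii) and \eqref{Gamma}, $\min h_\al\ge e^{-C(1+t)}$, so $T=\infty$. Since $\Gamma\lesssim1+t$ and $\|u\|\in L^2(0,\infty)$, the Cauchy--Schwarz inequality gives
\[
r(t)=o(t).
\]
Then (iv) yields $\Gamma\gtrsim t$ for large $t$, which proves \eqref{exp}.

The energy is essentially nonincreasing, so it has a limit $\Phi_\infty$. The functions $E_c$ and $|V|^2$ are integrable on $(0,\infty)$. Hence the oscillation of $\Phi(q)$ on $[t-1,t]$ tends to $0$, and this interval contains times at which $E_c$ tends to $0$. It follows that $\Phi(q(t))\to\Phi_\infty$, and that $E_c\to0$ outside a null set. Moreover \eqref{impulse} gives
\begin{equation}\label{avg}
\cD_\al(q(t))\,|\ln h_\al(t)|=\int_0^t\lambda_\al(q(s))\,ds+o(t).
\end{equation}

Let $\cC_\infty=\cC\cap\{\Phi=\Phi_\infty\}$. Consider any sequence $t_n\to\infty$ along which
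\[
q(t_n)\to q^*,\qquad\frac{\Gamma_\al(t_n)}{t_n}\to\Gamma^*_\al\ge0,\qquad\frac1{t_n}\int_0^{t_n}\delta_{q(s)}\,ds\rightharpoonup\mathfrak m .
\]
Every sequence has such a subsequence. By Proposition \ref{key}(iii), the probability measure $\mathfrak m$ is supported in $\cC_\infty$. If $\Gamma_\al^*>0$, the contact $\al$ is closed at $q^*$. Since $\chi$ is arbitrary in \eqref{impulse},
\begin{equation}\label{meas}
\Gamma_\al^*\,\delta_{y_\al(q^*)}=\int\lambda_\al(q)\,\delta_{y_\al(q)}\,d\mathfrak m(q).
\end{equation}

Now assume A4. The loads $L_j$ are the same at all points of $\cC_\infty$. Project \eqref{meas} on $\pa S_j$ and sum over the pairs that contain $j$:
\begin{equation}\label{loads}
\sum_{\al\ni j}\Gamma_\al^*\,\delta_{y_\al^j(q^*)}=L_j,\qquad j=0,\dots,N.
\end{equation}
In any configuration, distinct closed contacts occur at distinct points of $\pa S_j$. This has two consequences.

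First, $L_j\ge0$ by \eqref{loads}, so every point of $\cC_\infty$ is an equilibrium.

Second, either $\Gamma_\al^*=0$, or the points $y_\al(q^*)$ are atoms of the loads and $\Gamma_\al^*$ is their weight. There are only finitely many possibilities. The set of limit points of the bounded continuous curve $t\mapsto(q(t),(\Gamma_\al(t)/t)_\al)$ is connected. Therefore $\Gamma_\al^*$ does not depend on the sequence, and neither does $y_\al(q^*)=:y_\al^*$ when $\Gamma_\al^*>0$.

We return to \eqref{meas}, where $\lambda_\al(q)\ge0$. For $\mathfrak m$-a.e.\ $q$, either $\lambda_\al(q)=0$, or $\Gamma_\al^*>0$ and $y_\al(q)=y_\al^*$. In the second case $\lambda_\al(q)$ is the weight of this atom, namely $\Gamma_\al^*$. Comparing total masses, we find $\lambda_\al=\Gamma_\al^*$ almost everywhere. So every limit measure $\mathfrak m$ is supported in the compact set
\[
\mathcal S=\{q\in\cC_\infty:\ \lambda_\al(q)=\Gamma_\al^*\text{ for all }\al,\ \ y_\al(q)=y_\al^*\text{ if }\Gamma_\al^*>0\}.
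\]
Hence $\operatorname{dist}(q(t),\mathcal S)\to0$ outside a set of times of density zero. Choose $q_\infty$ in the support of one of the measures $\mathfrak m$. Statements (i) and (ii) follow.

For (iii), let $q\in\mathcal S$. Let $g_i$ be the displacement that takes $S_i$ from its position in $q_\infty$ to its position in $q$, with $g_0=\mathrm{id}$. By A4, the rotation part of $g_i$ fixes $e_3$. If $\{i,j\}$ is loaded, $g_i$ and $g_j$ agree on the contact point and on the normal. So $g_i=g_j$ if this normal is not vertical. If it is vertical, they differ by a rotation about it. Finally, every solid is linked to the wall by a chain of loaded contacts. Otherwise, the vertical translation of an unlinked cluster would show that its total weight is zero. This proves (iii).

For (iv), the set of limit points of $q(t)$ is connected, contains $q_\infty$, and lies in $\{\Phi=\Phi_\infty\}$. A strict local minimizer is isolated in this level set. \qed

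\section{Proof of Theorem \ref{thm2}}\label{sec4}

\paragraph{Slow coordinates.}
We start with case (a). Let $I$ be the set of closed contacts of $q_\infty$. We write $\bar\lambda_\al=\lambda_\al(q_\infty)>0$ and $h=\sum_{\al\in I}h_\al$. Complete $(h_\al)_{\al\in I}$ to a chart by coordinates $Y$ that vanish at $q_\infty$. We choose them so that, on the tangent space, $\cK=|Y|^2$ and $\mathcal H=\sum\kappa_kY_k^2$, with $\kappa=\kappa_1\le\kappa_2\le\cdots$.

The form $\cK_q=\sum_I\bar\lambda_\al c_\al(q)^{-1}K_\al(q)$ is a metric on the level sets of $(h_\al)_{\al\in I}$ near $q_\infty$. Let $\xi_k$ be the gradient of $Y_k$ for this metric. Then $dh_\al[\xi_k]=0$ for $\al\in I$, and
\begin{equation}\label{slow}
\begin{gathered}
\cK_q(\xi_k,V)=dY_k[V]+O\Big(\sum_I|dh_\al[V]|\Big),\qquad d\Phi[\xi_k]=\kappa_kY_k+O(|Y|^2+h),\\
\Phi-\Phi(q_\infty)\asymp|Y|^2+h,\qquad\lambda_\al(q)=\bar\lambda_\al+O(|Y|+h).
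\end{gathered}
\end{equation}
If $q(t)\to q_\infty$, then \eqref{impulse} gives $\Gamma_\al/t\to\bar\lambda_\al$.

In case (b), the critical configurations are the lowest and highest positions of the ball. Their forces are $w$ and $-w$, where $w=w_1$. Formula \eqref{avg} excludes the highest ones. So $X(t)\to X_\infty$ and $\Gamma_\al/t\to w$.

We take for $Y$ multiples of the horizontal coordinates of $X-X_\infty$, and for $\xi^\al$ the normal translation. We attach to each tangential translation $U$ the tangential angular velocity that minimizes $\cK_q$. The minimum is a positive definite form $\hat\cK_q(U,U)$. For these minimizing velocities $\xi$, and for any $V$ with $dh_\al[V]=0$, the number $\cK_q(\xi,V)$ depends only on the two translation parts. The construction above, applied to $\hat\cK_q$, gives \eqref{slow} again, for every orientation of the ball.

Let us compute the $\kappa_j$. At the bottom, $A$ has eigenvalues $A_j=1/a-k_j$. For a motion in the $j$-th principal plane, $\sigma=-U/a+A_j\tau/2$, and $\tau$ is arbitrary. Minimizing over $\tau$, we get
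\[
\hat\cK=\frac{w\tr A}6\cdot\frac{6U^2}{a^2A_j(\tr A+2A_j)} .
\]
The center moves on a surface of curvatures $k_j/(aA_j)$, so $\mathcal H=wk_jU^2/(aA_j)$. The quotient is $\kappa_j=ak_j(1+2A_j/\tr A)$, as stated.

\paragraph{The reduced equation.}
Put $\tilde E=E-\Phi(q_\infty)$ and $\varrho(t)=\max_I|\Gamma_\al(t)/t-\bar\lambda_\al|$. Let $t_0$ be a time from which \eqref{energy} holds. Assume that $q(t_0)$ is close to the equilibrium and that
\[
\eps=\tilde E(t_0)^{1/2}+\varrho(t_0)+t_0^{-1/2}
\]
is small. For the solutions in (a) and (b), this is true for almost all large $t_0$. By \eqref{energy} and \eqref{slow}, the solution stays near the equilibrium.

Let $t_n=2^nt_0$ and $I_n=[t_n,t_{n+1}]$. Let $e_0^2=\tilde E(t_0)$, and for $n\ge1$ let $e_n^2$ be the essential supremum of $\tilde E$ on $[t_n,\infty)$. For $t\ge t_n$,
\[
|Y|^2+h+|M_{\xi_k}|^2+\int_{t_n}^\infty\|u\|^2\lesssim e_n^2 .
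\]
Proposition \ref{key}(ii) gives $\Gamma\lesssim t$. Then \eqref{impulse} and \eqref{slow} give
\begin{equation}\label{rho}
\varrho_n:=\sup_{I_n}\varrho\lesssim2^{-n}\eps+\sum_{j\le n}2^{j-n}e_j\lesssim\eps .
\end{equation}
Thus $G_\al\asymp t$ for $\al\in I$, and $h\lesssim e^{-2ct}$ for some $c>0$. By Lemma \ref{drag}(b), $t|h_\al'|+t^{1/2}|V|_\al\lesssim\|u\|$. Taking $\xi=\xi_k$ in \eqref{star}, we obtain
\[
M_{\xi_k}'=-\kappa_kY_k-tY_k'+O\big(|Y|^2+h+\|u\|+\|u\|^2+\varrho\,t^{1/2}\|u\|\big).
\]
So $Z_k=Y_k+M_{\xi_k}/t$ satisfies
\begin{equation}\label{ode}
Z_k'+\frac{\kappa_k}tZ_k=f_k,\qquad\int_{I_n}|f_k|\lesssim\eps_ne_n,\qquad\eps_n:=e_n+\varrho_n+t_n^{-1/2}.
\end{equation}

\paragraph{Conclusion.}
There is $s\in I_n$, admissible in \eqref{energy}, with $\tilde E(s)\le e_n^2$ and $E_c(s)\lesssim e_n^2/t_n$. By \eqref{slow},
\[
e_{n+1}\le\tilde E(s)^{1/2}\lesssim|Z(s)|+t_n^{-1/2}e_n+e^{-ct_n}.
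\]
Solving \eqref{ode}, with $|Z(t_0)|\lesssim e_0$, we get
\[
2^{\kappa(n+1)}e_{n+1}\lesssim\bar e+\sum_{j\le n}\eps_j2^{\kappa j}e_j,\qquad\bar e:=e_0+e^{-ct_0/2}.
\]
The discrete Gronwall lemma yields $2^{\kappa n}e_n\lesssim\bar e\prod_{j<n}(1+C\eps_j)$.

We use this twice. Since $\eps_j\lesssim\eps$ is small, it first gives $e_n\lesssim2^{-\kappa n/2}\bar e$. By \eqref{rho}, $\sum_j\eps_j\lesssim\eps$. It then gives $e_n\lesssim2^{-\kappa n}\bar e$, and hence
\[
\int_{t_0}^\infty(t/t_0)^\kappa|f_k|\,dt\lesssim\eps\,\bar e .
\]
Therefore $(t/t_0)^\kappa Z_k$ converges. The limit is $0$ if $\kappa_k>\kappa$, and it is $Z_k(t_0)+O(\eps\bar e)$ if $\kappa_k=\kappa$. Since $Y-Z=O(t^{-1-\kappa})$ and $h$ is exponentially small, (a) and (b) follow.

It remains to find data with a nonzero limit. The system is autonomous, so we may call $t_0$ the initial time. Take $u=0$ and $Y=(\delta,0,\dots,0)$, and choose the gaps so that $\Gamma_\al=\bar\lambda_\al t_0+O(1)$. If $\delta$ is small and then $t_0$ is large, we have $\eps\asymp\bar e\asymp\delta$. So $(t/t_0)^\kappa Z_1\to\delta+O(\delta^2)\ne0$. The conditions used are open in $(q_0,u_0)$, with $u_0$ measured in $L^2$. \qed

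\section{Proof of Theorem \ref{thm3}}\label{sec5}

All constants below are independent of $\beta$ and of the solution. By Proposition \ref{key}(ii), $\Gamma\lesssim1+t$. If $T_\beta<\infty$, some gap tends to $0$ as $t\to T_\beta$, and \eqref{Gamma} gives $|\ln\beta|\lesssim1+T_\beta$. This is the lower bound.

For the upper bound we need a uniform substitute for $r(t)=o(t)$. For $1\le s\le t<T_\beta$,
\begin{equation}\label{rsplit}
r(t)\lesssim s+t\Big(\int_s^t\|u\|^2\Big)^{1/2}.
\end{equation}
Apply this with $s=L^kt_0$ and $t=L^{k+1}t_0$, where $L$ is large, and use the pigeonhole principle in $k$. We obtain:
\begin{equation}\label{pigeon}
\begin{gathered}
\text{for each $\eps>0$ there is $M$ such that, if $t_0\ge1$ and $Mt_0<T_\beta$,}\\
\text{then $r(t)\le\eps t$ for some $t\in[t_0,Mt_0]$.}
\end{gathered}
\end{equation}
For $\eps$ small, Proposition \ref{key}(iv) gives $t_0\le t\lesssim\Gamma(t)\lesssim|\ln\beta|$. Hence $T_\beta\lesssim|\ln\beta|$.

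Now make the assumptions on $\mathcal W$, and let $\Phi_*$ be the minimum of $\Phi$ on $\mathcal W$. The solution stays in $\mathcal W$, and the minimizers are exactly the critical configurations in $\mathcal W$. Fix $\delta>0$. Apply Proposition \ref{key}(iii) to $\mathcal X=\mathcal W\cap\{\Phi\ge\Phi_*+\delta\}$, together with \eqref{pigeon} and the bound on $\int E_c$. For small $\beta$, we find a time $s\le C_\delta$, admissible in \eqref{energy}, at which $E(s)\le\Phi_*+2\delta$.

After this time, $\Phi(q)\le\Phi_*+2\delta$ and the remaining dissipation is $O(\delta)$. So $q(t)$ stays at distance $o_\delta(1)$ from the minimizers, and \eqref{rsplit} gives $r(t)\lesssim C_\delta+\delta^{1/2}t$. Let $\lambda_\al$ and $\cD_\al$ denote the values on the minimizers. We use \eqref{impulse} with $\chi=1$, and let first $\beta$ and then $\delta$ tend to $0$:
\[
\Gamma_\al(T_\beta^-)=\lambda_\al T_\beta+o(|\ln\beta|).
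\]
For every loaded contact, \eqref{Gamma} gives $\lambda_\al T_\beta\le(\cD_\al+o(1))|\ln\beta|$. A contact that closes at time $T_\beta$ has $\Gamma_\al\gtrsim|\ln\beta|$. It is therefore loaded, and equality holds for it. \qed

\appendix

\section{Construction of the test function and estimates}\label{appA}

\subsection{Preliminaries}

Fix a pair with $h=h_\al\le\delta_0$, and drop the index. In the gap, $\nabla$ and $\dv$ act on $x\in\R^2$, and we write $v=(v_\parallel,v_3)$. The traces on $z=z_\pm(x)$ are denoted by $v^\pm(x)$. We set
\[
H_\beta=H+\beta,\qquad\zeta=\frac{z-z_-}H,\qquad\cG=\{|x|<r_0,\ z_-<z<z_+\}.
\]
Integrals with no indicated domain are taken over $|x|<r_0$. Let $\eta(x)$ be a radial cut-off, equal to $1$ for $|x|\le r_0/2$ and supported in $|x|<r_0$.

We use $h$ as one of the local coordinates of $q$. For a weight $\omega=H^aH_\beta^{a'}$, a function of $(x,\zeta,q)$ belongs to $\cO(\omega)$ if it and all its derivatives are bounded by $C\omega$, up to the following losses: a factor $H^{-1/2}$ for each derivative in $x$, a factor $H^{-1}$ for each derivative in $h$, and no loss for $\zeta$ or the other coordinates of $q$. These classes multiply. They contain
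\[
x,\ \nabla z_\pm\in\cO(H^{1/2}),\qquad H^{\pm1}\in\cO(H^{\pm1}),\qquad(H+k\beta)^{-1}\in\cO(H_\beta^{-1})\quad(k>0).
\]
In the variables $(x,z)$, the operator $\nabla$ costs $H^{-1/2}$ and $\pa_z$ costs $H^{-1}$.

For a rigid velocity $\xi$, let $R_-$ and $R_+$ be the velocity fields of the lower and upper solids. Put
\[
\tau(x)=(R_+-R_-)_\parallel^+,\qquad s(x)=(R_+-R_-)_3^+-\tau\cdot\nabla z_+,\qquad b(x)=s+\tfrac12\dv(H\tau).
\]
Then $s_0:=s(0)=dh[\xi]$ and $\dv\tau=O(|x||\xi|)$. Taylor's formula gives, for $|\xi|\le1$,
\begin{equation}\label{b}
b=s_0+\sigma(\xi)\cdot x+\cO(H).
\end{equation}
A subscript $v$ refers to the rigid part $V$ of a field $v\in\cV(q)$.

{\em In $\cG$ we always subtract $R_-$ from the fields of $\cV(q)$.} This changes neither $D(v)$ nor $[v]$. Then
\begin{equation}\label{kin}
v_3^-=\nabla z_-\cdot v_\parallel^-,\qquad v_3^+=s_v+\nabla z_+\cdot v_\parallel^+ .
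\end{equation}
The fluxes $Q_v=\int_{z_-}^{z_+}v_\parallel\,dz$ and $J_v=Q_v-\frac12H\tau_v$ satisfy $-\dv Q_v=s_v$ and $-\dv J_v=b_v$.

\begin{lemma}\label{hardy}
Let $m=H^2(H+6\beta)/12$. For $v\in\cV(q)$,
\[
\int_\cG\frac{|v|^2}{HH_\beta}+\int\frac{|v^+|^2+|v^-|^2+|\tau_v|^2}{H_\beta}+\int\frac{|Q_v|^2+|J_v|^2}m\lesssim\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Consider the cell $\mathsf C$ of the gap above a disc $B(x_0,H(x_0))$. It is the image of the unit cylinder under a map that is $C^1$-close to a dilation. Korn's inequality and the trace inequality on the cylinder survive such a perturbation. They give
\[
H^{-2}\int_{\mathsf C}|v|^2+H^{-1}\int_B|v^+|^2\lesssim\int_{\mathsf C}|D(v)|^2+H^{-1}\int_B|v^-|^2 .
\]
Multiply by $H/H_\beta$, recall that $v^-=[v]$, and sum over a Besicovitch covering. This bounds the terms in $v$ and $v^\pm$. For the others, use $\tau_v=(v-[v])^+_\parallel$ and $|Q_v|^2\le H\int|v|^2dz$.
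\end{proof}

Define $\Pi(H)=\int_H^\infty dt/m(t)$ and $\Pi_1(H)=\int_H^\infty\Pi$. We have
\[
m\Pi-\frac H2=H^2\int_H^\infty\frac{6\beta(t-H)}{t^3(t+6\beta)}\,dt,
\]
so that
\begin{equation}\label{Pi}
0\le m\Pi-\frac H2\le\frac{6\beta H}{H+6\beta},\qquad\Pi\asymp\frac1{HH_\beta},\qquad\Pi_1\lesssim\frac1H .
\end{equation}
The function $\Pi_1/6-1/(H+2\beta)$ vanishes if $\beta=0$. It is homogeneous of degree $-1$ in $(H,\beta)$, and it is integrable on $(0,\infty)$ when $\beta=1$. Also, the image of $\eta\,dx$ under $H$ has a bounded density. Therefore
\begin{equation}\label{log}
\frac16\int\eta\Pi_1=\int\frac\eta{H+2\beta}+O(1)=\frac{2\pi}{\sqrt{\det A}}|\ln(h+\beta)|+O(1).
\end{equation}
Put $\Lambda=\int\eta/H_\beta$ and $\cN=\int\eta\Pi$. Then $\Lambda\asymp1+|\ln(h+\beta)|$, and $\Lambda\lesssim\cN^{1/2}$ by Cauchy--Schwarz. We have $x=A^{-1}\nabla H+O(|x|^2)$ and $\Pi\nabla H=-\nabla\Pi_1$. An integration by parts gives, for unit vectors $e$ and $e'$,
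\begin{equation}\label{moments}
\int\eta\Pi\,(e\cdot x)=O(\Lambda),\qquad\int\eta\Pi\,(e\cdot x)(e'\cdot x)=e\cdot A^{-1}e'\int\eta\Pi_1+O(1).
\end{equation}

\begin{lemma}\label{flux}
For $v\in\cV(q)$, we have $\cN^{1/2}|dh[V]|+\Lambda^{1/2}|V|_\al\lesssim\|v\|$.
\end{lemma}

\begin{proof}
The bound on $\tau_v(0)$ follows from Lemmas \ref{hardy} and \ref{poinc}. Next, multiply $-\dv J_v=b_v$ by $\eta\Pi$ and by $\eta\Pi\,\sigma_v\cdot x$. We have $m|\nabla\Pi|^2\lesssim\Pi$ and $m|\nabla(x\Pi)|^2\lesssim1/H_\beta$. So \eqref{b}, \eqref{moments} and Lemma \ref{hardy} give
\[
\cN|s_v(0)|\lesssim\cN^{1/2}\|v\|+\Lambda|V|,\qquad\Lambda|\sigma_v|^2\lesssim|\sigma_v|\big(\Lambda^{1/2}\|v\|+\Lambda|s_v(0)|+|V|\big).
\]
We conclude with $1\lesssim\Lambda\lesssim\cN^{1/2}$ and $|V|\lesssim\|v\|$.
\end{proof}

\subsection{Construction}

Where $H\ll\beta$ the flow is almost a plug flow. Its horizontal viscous stress must be balanced if the remainder is to be uniform in $h$. For planar vector fields, set
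\[
\mathsf T(U)=\nabla U+\nabla U^T+2(\dv U)I,\qquad\cB_HJ=-\frac1H\dv\big(H\,\mathsf T(J/H)\big).
\]

\begin{lemma}\label{corr}
Let $k(x)=\frac12x\cdot Ax$. There are functions $\psi$ and $p_1$ on $\R^2\setminus\{0\}$, homogeneous of degrees $2$ and $-2$, such that
\begin{equation}\label{cell}
\frac2{k^2}\nabla^\perp\psi+\cB_k(Ax+\beta\nabla^\perp\psi)=-\nabla p_1 .
\end{equation}
On the unit circle they are bounded, with all their derivatives in the angle and in $A$. The bounds are uniform in $\beta$, and in $A$ on compact sets of positive matrices.
\end{lemma}

\begin{proof}
Write $\psi=|x|^2\Psi(\theta)$. The left side $\mathsf F$ of \eqref{cell} is homogeneous of degree $-3$. The condition $\operatorname{curl}\mathsf F=0$ is an equation $(\mathsf L_2+\beta\mathsf L_4)\Psi=f$ on the circle, with smooth coefficients. Test it with $\psi$ on $1<|x|<2$. The boundary terms cancel by homogeneity, and the quadratic form is
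\[
\int_{1<|x|<2}\Big(\frac{2|\nabla\psi|^2}{k^2}+2\beta k\big(|D(U)|^2+(\dv U)^2\big)\Big),\qquad U=\frac{\nabla^\perp\psi}k .
\]
It controls $\|\Psi\|_{H^1}^2+\beta\|\Psi\|_{H^2}^2$. The Lax--Milgram lemma gives a unique solution. Differentiating $l$ times and testing with $\pa_\theta^l\Psi$, we get
\[
\|\Psi\|_{H^{l+1}}^2+\beta\|\Psi\|_{H^{l+2}}^2\lesssim\|f\|_{H^l}^2+\|\Psi\|_{H^l}^2+\beta\|\Psi\|_{H^{l+1}}^2 .
\]
The bounds follow by induction on $l$. Derivatives in $A$ solve equations of the same form. Finally, a curl-free field of degree $-3$ satisfies $\mathsf F=-\frac12\nabla(x\cdot\mathsf F)$.
\end{proof}

\paragraph{The flux.}
Let $|\xi|\le1$. Define $a_0\in\R$ and $a_1\in\R^2$ by
\[
a_0=-\frac{s_0}{\tr A},\qquad\big(\tr A+\tfrac12A\big)a_1=-\sigma(\xi)-a_0\nabla\Delta H(0).
\]
Put $J_0=(a_0+a_1\cdot x)\nabla H-\frac12Ha_1$. Then $\dv J_0=(a_0+a_1\cdot x)\Delta H+\frac12a_1\cdot\nabla H$. By \eqref{b}, $b+\dv J_0$ is a smooth function of the form $O(|x|^2)+hO(1)$. Let
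\[
J_1=-x\int_0^1t\,(b+\dv J_0)(tx)\,dt\in\cO(H^{3/2}),\qquad J_2=a_0\beta\,\nabla^\perp(\vartheta\psi).
\]
Here $\vartheta$ is a smooth function of $|x|^2/h$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The flux $J=J_0+J_1+J_2$ belongs to $\cO(H^{1/2})$, and $-\dv J=b$.

\paragraph{The inner field.}
We use the Couette--Poiseuille profile with slip, as in \cite{Ho,GH12,GHW}:
\[
\varphi_\parallel=\tau\,\frac{H\zeta+\beta}{H+2\beta}+6J\,\frac{H\zeta(1-\zeta)+\beta}{H(H+6\beta)},\qquad\varphi_3=-\dv\int_{z_-}^z\varphi_\parallel\,dz .
\]
Its flux is $Q=\frac12H\tau+J$. So it is divergence free and satisfies \eqref{kin}. Direct computation gives
\begin{equation}\label{profile}
\pa_z^2\varphi_\parallel=-\frac Jm,\qquad(\pa_z\varphi_\parallel)^+=\frac\tau{H+2\beta}-\frac{HJ}{2m},\qquad[\varphi]_\parallel^\pm=\mp\beta(\pa_z\varphi_\parallel)^\pm ,
\end{equation}
and
\[
\tilde\varphi:=\varphi_\parallel-\frac QH=\tau\,\frac{H(\zeta-\frac12)}{H+2\beta}+J\,\frac{6\zeta(1-\zeta)-1}{H+6\beta}.
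\]
Hence
\begin{equation}\label{sizes}
\varphi_\parallel\in\cO(H^{-1/2}),\quad\varphi_3\in\cO(1),\quad\tilde\varphi\in\cO(H^{1/2}H_\beta^{-1}),\quad|\nabla_{x,z}\varphi|\lesssim H^{-1}H_\beta^{-1/2}.
\end{equation}
We write $\varphi^\al$ for this field with $R_-$ added back. It does not depend on the choice of the horizontal axes.

\paragraph{The global field.}
For $j\ge1$ let $d_j$ be the distance to $S_j$, and let $d_0$ be a smooth defining function of $\Omega$. Let $\mathsf A_i$ be a polynomial vector potential of the velocity of $S_i$. The field
\[
\varphi^0=\operatorname{curl}\sum_{i=1}^N\mathsf A_i\prod_{j\ne i}\frac{d_j^2}{d_i^2+d_j^2},
\]
where $j$ runs from $0$ to $N$, has the prescribed rigid values on $\pa F$. It is uniformly smooth away from the centers of the narrow gaps.

In a gap, $\varphi^\al-\varphi^0$ is divergence free and tangent to both surfaces. Let $\mathsf P=\int_{z_-}^z(\varphi^\al-\varphi^0)_\parallel\,dz$. Then $\dv\mathsf P^+=0$, so $(\mathsf P_2^+,-\mathsf P_1^+)=\nabla\mathsf p$. We normalize $\mathsf p$ to have zero mean on $r_0<|x|<2r_0$. The potential
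\[
\mathsf B_\al=(\mathsf P_2,-\mathsf P_1,0)-\nabla_{x,z}\big((3\zeta^2-2\zeta^3)\,\mathsf p\big)
\]
vanishes on both surfaces, and its curl is $\varphi^\al-\varphi^0$. It is uniformly smooth for $r_0\le|x|\le2r_0$.

Let $\theta(h)$ be a cut-off, equal to $1$ for $h\le\delta_0/2$ and to $0$ for $h\ge\delta_0$. We define in the fluid
\[
\varphi_q[\xi]=\varphi^0+\sum_\al\theta(h_\al)\operatorname{curl}\big(\eta(x/2)\,\mathsf B_\al\big).
\]
It belongs to $\cV(q)$, and it equals $\varphi^\al$ in $\cG$ when $h_\al\le\delta_0/2$. Outside the parts $|x|<r_0/2$ of these narrow gaps, it is uniformly smooth in $(q,x)$, and $[\varphi]=O(\beta)$.

Finally, let $\nu=\frac12\int_{S^1}p_1$ and
\begin{equation}\label{G}
G_\al=\frac{\theta(h)}6\Big(\int\eta\Pi_1(H)+\nu\,(h\ln h-h)+C_0\Big),
\end{equation}
where the constant $C_0$ makes the bracket positive.

\subsection{Proof of Lemma \ref{drag}}

Part (a) follows from \eqref{log}. Part (b) follows from Lemma \ref{flux}, since $G\lesssim\Lambda\lesssim\cN^{1/2}$. For (c), we write $\equiv$ for equality up to $O(\|v\|)$. The outer region and the pairs with $h_\al\ge\delta_0/2$ contribute $O(\|v\|)$. So it suffices to compute, for one gap with $h\le\delta_0/2$, the form $\cE_\eta(\varphi,v)$ obtained by inserting the weight $\eta$ in $\cE$.

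\paragraph{\em Negligible terms.}
By Lemma \ref{hardy},
\begin{equation}\label{neg0}
\int_\cG H^{-1}H_\beta^{-1/2}|v|+\int H_\beta^{-1/2}|v^\pm|\lesssim\|v\| .
\end{equation}
Also $\int\mathsf F\cdot J_v\equiv0$ whenever $\int m|\mathsf F|^2\lesssim1$. We claim that
\begin{align}
\int_\cG\eta\,\mathsf F:\nabla v_\parallel&\equiv0&&\text{if }\mathsf F\in\cO(H^{-1/2}H_\beta^{-1/2}),\label{neg1}\\
\int_\cG\eta\,\pa_z\mathsf X\cdot\nabla v_3&\equiv0&&\text{if }\mathsf X\in\cO(H_\beta^{-1/2}).\label{neg2}
\end{align}
For \eqref{neg1}, integrate by parts in $x$. The boundary terms carry a factor $\nabla z_\pm$, and \eqref{neg0} applies. For \eqref{neg2}, use the identity
\[
\int_\cG\pa_z(\eta\mathsf X)\cdot\nabla v_3=\int_\cG\dv(\eta\mathsf X)\,\pa_zv_3-\int\dv(\eta\mathsf X^+)\,v_3^++\int\dv(\eta\mathsf X^-)\,v_3^- .
\]
The first term is covered by \eqref{neg1}, because $\pa_zv_3=-\dv v_\parallel$. In the other two, insert \eqref{kin}. The terms in $v_\parallel^\pm$ are covered by \eqref{neg0}. The remaining one is $\int\eta\mathsf X^+\cdot\nabla s_v=O(|V|)$.

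\paragraph{\em Reduction to the fluxes.}
Both fields are divergence free, so
\[
2D(\varphi):D(v)=\pa_z\varphi_\parallel\cdot\pa_zv_\parallel+\pa_z\tilde\varphi\cdot\nabla v_3+\nabla\varphi_3\cdot(\pa_zv_\parallel+\nabla v_3)+\mathsf T(\tilde\varphi):\nabla v_\parallel+\mathsf T(Q/H):\nabla v_\parallel .
\]
The second and fourth terms are negligible by \eqref{sizes}, \eqref{neg2} and \eqref{neg1}. The third is negligible because $\nabla\varphi_3$ is bounded in $L^2(\cG)$, and $\pa_zv_\parallel+\nabla v_3$ consists of entries of $2D(v)$.

We integrate the first term by parts in $z$, and add the boundary term of $\cE_\eta$. The jumps are tangent to the surfaces. So that boundary term is $\beta^{-1}\sum_\pm\int\eta[\varphi]_\parallel^\pm\cdot[v]_\parallel^\pm$, up to an error
\[
\sum_\pm\int H|\pa_z\varphi_\parallel^\pm|\,|[v]^\pm|\lesssim\sum_\pm\int H_\beta^{-1/2}|[v]^\pm|\lesssim\|v\| .
\]
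By \eqref{profile} the jumps of $v$ cancel, and we are left with
\[
\int\eta\Big((\pa_z\varphi_\parallel)^+\cdot\tau_v+\frac Jm\cdot Q_v\Big)=\int\eta\Big(\frac{\tau\cdot\tau_v}{H+2\beta}+\frac Jm\cdot J_v\Big).
\]

In the fifth term, $\mathsf T(Q/H)\in\cO(H^{-1})$ does not depend on $z$. With $\bar v=Q_v/H$,
\[
\int_{z_-}^{z_+}\nabla v_\parallel\,dz=H\nabla\bar v-(v_\parallel^+-\bar v)\otimes\nabla z_++(v_\parallel^--\bar v)\otimes\nabla z_- .
\]
Here $v_\parallel^+-\bar v=\int\zeta\,\pa_zv_\parallel\,dz$ and $v_\parallel^--\bar v=\int(\zeta-1)\,\pa_zv_\parallel\,dz$. So the last two terms contribute $\int_\cG\eta\,\mathsf F\cdot\pa_zv_\parallel$, with $\mathsf F\in\cO(H^{-1/2})$. This field is bounded in $L^2(\cG)$, so we may replace $\pa_zv_\parallel$ by $-\nabla v_3$. As $\mathsf F=\pa_z\mathsf X$ with $\mathsf X\in\cO(H^{1/2})$, the result is negligible by \eqref{neg2}.

The term $H\nabla\bar v$ gives $\int\eta\,\cB_HQ\cdot Q_v$, up to a negligible term containing $\nabla\eta$. We may replace $Q_v$ by $J_v$, because $\cB_HQ\in\cO(H^{-3/2})$. We may then replace $Q$ by $J$, because $\cB_H(H\tau)\in\cO(H^{-1})$. Altogether,
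\begin{equation}\label{reyn}
\cE_\eta(\varphi,v)\equiv\int\eta\,\frac{\tau\cdot\tau_v}{H+2\beta}+\int\eta\Big(\frac Jm+\cB_HJ\Big)\cdot J_v .
\end{equation}

\paragraph{\em The pressure.}
Let $\mathfrak p=(a_0+a_1\cdot x)\Pi(H)+a_0\vartheta p_1$. Then $J/m+\cB_HJ+\nabla\mathfrak p=\mathsf F_1+\mathsf F_2$, where
\[
\mathsf F_1=\frac{(m\Pi-\frac12H)a_1+J_1}m,\qquad\mathsf F_2=\frac{J_2}m+\cB_HJ+a_0\nabla(\vartheta p_1).
\]
By \eqref{Pi}, $\int m|\mathsf F_1|^2\lesssim\int(\beta^2H_\beta^{-3}+1)\lesssim1$.

For $|x|^2\ge2h$ we compare $\mathsf F_2$ with \eqref{cell}. We have
\[
H-k=h+O(|x|^3),\qquad J-a_0(Ax+\beta\nabla^\perp\psi)\in\cO(H),\qquad\frac\beta m=\frac2{H^2}\Big(1-\frac H{H+6\beta}\Big),
\]
with the corresponding bounds on derivatives in $x$. Hence
\[
|\mathsf F_2|\lesssim H^{-3/2}\Big(\frac hH+H^{1/2}+\frac H{H_\beta}\Big).
\]
This also holds for $|x|^2\le2h$, where $h\asymp H$ and each term of $\mathsf F_2$ is $O(H^{-3/2})$. So $\int m|\mathsf F_2|^2\lesssim\int(h^2H^{-3}+1)\lesssim1$. Since $-\dv J_v=b_v$, formula \eqref{reyn} becomes
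\begin{equation}\label{final}
\cE_\eta(\varphi,v)\equiv\int\eta\,\frac{\tau\cdot\tau_v}{H+2\beta}-\int\eta\,(a_1\cdot x)\,\Pi\,b_v-a_0\int\eta\,(\Pi+\vartheta p_1)\,b_v .
\end{equation}

\paragraph{\em Identification of the three terms.}
By \eqref{log}, the first term is $G\,\tau_\al(\xi)\cdot\tau_\al(V)+O(|V|)$. By \eqref{b} and \eqref{moments}, the second is
\[
-6G\,a_1\cdot A^{-1}\sigma_\al(V)+O\big(\Lambda|dh[V]|+|V|\big),
\]
and this error is negligible by Lemma \ref{flux}. Since $-a_1=(\tr A+\frac12A)^{-1}\sigma_\al(\xi)+O(|s_0|)$, these two terms add up to
\[
GK_\al(\xi,V)+O(|s_0|\,G|V|_\al)+O(\|v\|).
\]

The third term is an exact derivative. The computation is a variant of the entropy identity for thin films \cite{BF}. Move the solids with velocity $V$, and let $\tilde R_-$ be the velocity field of the lower solid relative to the moving frame $(x,z)$. The kinematic conditions on the two graphs give
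\[
b_v=\pa_tH+\dv(H\mathsf Y),\qquad\mathsf Y=\tfrac12\tau_v+(\tilde R_-)_\parallel\big(x,\tfrac12(z_++z_-)\big).
\]
The horizontal part of a rigid field has no horizontal divergence, and $\nabla z_\pm(0)=0$. So $\dv\mathsf Y=O(|x||V|)$, and by \eqref{Pi},
\[
\int\eta\Pi\,b_v=-\frac d{dt}\int\eta\Pi_1+\int\eta(H\Pi+\Pi_1)\dv\mathsf Y+\int\Pi_1\nabla\eta\cdot\mathsf Y=-\frac d{dt}\int\eta\Pi_1+O(|V|).
\]
Moreover, by the homogeneity of $p_1$,
\[
\int\eta\,\vartheta p_1\,b_v=\nu|\ln h|\,dh[V]+O(|V|)=-\frac d{dt}\big(\nu(h\ln h-h)\big)+O(|V|).
\]
In view of \eqref{G}, the third term of \eqref{final} equals $6a_0\,dG[V]+O(|V|)$, and $6a_0=-c_\al\,dh[\xi]$. This proves (c). \qed

\subsection{Proof of Lemma \ref{inertia}}

In the solids and in the outer region, $|\varphi|+|\nabla\varphi|\lesssim1$ and $|\pa_t\varphi|\lesssim|V|$, so Lemma \ref{poinc} suffices. In a narrow gap, \eqref{sizes} gives $\int_\cG|\varphi|^2\lesssim1$.

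At fixed $(x,z)$ we have $|\pa_t\zeta|\lesssim|h'|/H+|V|$. The frame moves with a velocity $O(|V|)$. Hence \eqref{sizes} also gives
\[
|\pa_t\varphi|\lesssim|V|H^{-1}H_\beta^{-1/2}+|h'|H^{-3/2}.
\]
Write the fluid velocity as $R_-+v$, with $|R_-|\lesssim|V|$. Since $\int_\cG H^{-3/2}\lesssim1$, the part $R_-$ contributes $O(|V|^2)$ to both integrals. For $v$, Lemma \ref{hardy} gives $\int_\cG|v|^2|\nabla\varphi|\lesssim\|u\|^2$ and
\[
\int_\cG|v||\pa_t\varphi|\lesssim\|u\|\Big(|V|+|h'|\Big(\int\frac{H_\beta}H\Big)^{1/2}\Big)\lesssim\|u\|\big(|V|+|h'|\cN^{1/2}\big).
\]
We conclude with Lemmas \ref{poinc} and \ref{flux}. \qed

\section{Genericity of A3 and A4}\label{appB}

\begin{proposition}\label{generic}
Assume A1 and A2, and suppose that $\pa\Omega$ has positive principal curvatures. Keep the weights $w_i$ fixed. Add a polynomial $P_j$ of degree at most $2N-1$ to the support function of each solid, in its own frame, and a polynomial $P_0$ of the same kind to that of $\Omega$. Then A3 and A4 hold for Lebesgue-almost every value of $\mathsf t=(P_0,\dots,P_N,b_1,\dots,b_N)$ with small $P_j$.
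\end{proposition}

\begin{proof}
We use the following consequence of Sard's theorem. Let $f(\mathsf t,\cdot)$ be smooth on an open set where $\pa_{\mathsf t}f$ is onto. Then, for almost every $\mathsf t$, zero is a regular value of $f(\mathsf t,\cdot)$ on that set.

Near a closed contact, $h_\al$ extends to a smooth signed distance, which is jointly smooth in $(\mathsf t,q)$. Identify the points of each boundary with their normals by the Gauss map. For $j\in\al$, a variation $\dot P_j$ changes $h_\al$ by $-\dot P_j(y_\al^j)$ if $j\ge1$, and by $+\dot P_0(y_\al^0)$ if $j=0$. Each boundary carries at most $N$ closed contacts, at distinct points. Our polynomials take arbitrary values at any $2N$ distinct points.

For A3, fix a set $I$ of pairs and take $f=(h_\al)_{\al\in I}$. At a configuration whose closed contacts are $I$, a suitable $\dot P_j$ changes one of these $h_\al$ and no other. So $\pa_{\mathsf t}f$ is onto there. For almost every $\mathsf t$, the $dh_\al$ are therefore independent.

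For A4, fix two sets $I$ and $I'$, and put $\mathcal L_I(\mathsf t,q,\lambda)=\Phi(q)-\sum_I\lambda_\al h_\al(q)$. Take
\[
f=\mathcal L_I(\mathsf t,q,\lambda)-\mathcal L_{I'}(\mathsf t,q',\lambda')
\]
on the open set where it is defined and $\pa_{\mathsf t}f\ne0$. Two critical configurations with closed contacts $I$ and $I'$ and the same value of $\Phi$ give a zero of $f$ at which all derivatives in $(q,\lambda,q',\lambda')$ vanish. For almost every $\mathsf t$, such a point cannot lie in that open set. So it satisfies $\pa_{\mathsf t}f=0$.

By \eqref{Phi}, the derivatives in $b_i$ give $O_i^Te_3=O_i'^Te_3$. The derivatives in $P_j$ show that $L_j-L_j'$ vanishes on all our polynomials. This measure has at most $2N$ atoms, so it is zero. There are only finitely many choices of $I$ and $I'$, which ends the proof.
\end{proof}

\end{document}
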